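\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\Un}{\mathrm U(n)}
\newcommand{\hG}{\widehat G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Massless and massive phases of finite lattice gauge theories}
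\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Wilson's lattice gauge theory in dimension $d\ge4$, with an arbitrary finite gauge group $G\subseteq\Un$, we determine up to constant factors the weak couplings at which there is a mass gap. Let $\Delta_G$ be the least nonzero plaquette action. There is a gap for $\beta\ge C/\Delta_G$, and there is none for $C\le\beta\le c/\Delta_G$, where $C,c$ depend only on $n$ and $d$. Thus, up to conjugacy, all but finitely many finite subgroups of $\Un$, Abelian or not, have a massless phase.
\end{abstract}

\section{Introduction}

A lattice gauge theory attaches a random element of a compact group $G$ to each edge of $\Z^d$. Wilson \cite{Wil} proposed these models as a regularization of Yang--Mills theory. A central question is to find the inverse couplings $\beta$ at which correlations decay exponentially, that is, at which there is a mass gap. For $G=\mathrm{SU}(3)$ and $d=4$, a gap is conjectured at every $\beta$; see \cite{Cha}. For small $\beta$, every $G$ has a gap \cite{OS}.

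Adhikari and Cao \cite{AC} took up this question for finite, possibly non-Abelian groups. In four dimensions they proved exponential decay when
\[ \beta\ge(114+4\log|G|)/\Delta_G, \]
where $\Delta_G$ is the least action of a plaquette with nontrivial holonomy. In this regime almost all plaquettes equal the identity. As the group gets finer, $\Delta_G$ tends to zero, and a long range $1\ll\beta\ll1/\Delta_G$ is covered by neither result. This is the range in which a finite group could imitate a weakly coupled continuous one, since the plaquette variables are close to the identity but still fluctuate.

We show that there is no mass gap in this range, for any finite group. We also show that the gap is present as soon as $\beta\Delta_G$ exceeds a constant depending only on the dimensions of the representation and of the lattice. So $1/\Delta_G$ is the true order of the threshold. For finite groups, the analogue of the mass gap conjecture is therefore false, with at most finitely many exceptions in each matrix dimension. The conjecture for $\mathrm{SU}(n)$ itself is not settled here.

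\subsection{Previous work}

For finite Abelian groups at large $\beta$, exponential decay is due to Seiler \cite{Sei}, and Forsstr\"om \cite{For} gave a probabilistic proof. Borgs \cite{Bor} observed that the expansion of \cite{Sei} does not carry over to non-Abelian groups. For these, Cao \cite{Cao} computed Wilson loop expectations, and \cite{AC} proved decay of correlations by swapping parts of two independent configurations. Numerical work on the freezing transition of discretized gauge groups can be found in \cite{HJJOU}.

Guth \cite{Gut} and Fr\"ohlich and Spencer \cite{FS} established the Coulomb phase of the four-dimensional $\mathrm U(1)$ theory with the Villain action, and King \cite{Kin} treated the Wilson action. Elitzur, Pearson and Shigemitsu \cite{EPS} argued that $\Z_N$ theories have an intermediate phase of the same kind, and \cite{FS} proved its existence for large $N$. This is the closest predecessor of our result. See \cite{Yam} for the present numerical picture. We know of no earlier proof of a massless phase for the dihedral or binary dihedral groups, or for general families of finite non-Abelian groups.

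\subsection{Why the Abelian proofs do not extend}\label{sec:why}

The Abelian proofs start from Fourier duality. For a non-Abelian group, the dual weights are in general not positive, and the correlation inequalities that compare $\Z_N$ with $\mathrm U(1)$ are not available.

There is also a difficulty in finding the massless field. Take the dihedral group of order $2N$. At large $\beta$ a typical plaquette variable is a small rotation, and its angle is the natural field strength. But a gauge transformation by a reflection reverses this angle. Angles at distant plaquettes can only be compared by parallel transport, and the answer changes sign when the path crosses a defect. Even after this ambiguity is removed, the product of two angles is a nonlocal observable. A mass gap for local observables says nothing about it directly.

\subsection{Definitions and notation}

Let $G$ be a nontrivial closed subgroup of $\Un$, with Haar probability measure $\lambda_G$. Write $\|\cdot\|$ for the Hilbert--Schmidt norm, and set
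\[ s(g):=n-\Re\Tr g=\tfrac12\|g-1\|^2,\qquad \Delta_G:=\inf_{g\in G,\ g\ne1}s(g). \]
(In \cite{AC} one starts from an abstract group and a unitary representation. The condition $\Delta_G>0$ makes the representation faithful, so the setting is the same.)

A configuration $\sigma$ assigns an element $\sigma_{xy}=\sigma_{yx}^{-1}\in G$ to each oriented edge of $\Z^d$. The \emph{base} of a cell is its lowest vertex. For a plaquette $p$, let $\sigma_p$ be the product of the edge variables around $p$, starting at its base. A \emph{Gibbs state} is a probability measure on configurations with the following property. For each finite edge set $E$, the conditional law of $(\sigma_e)_{e\in E}$ given the other edges is proportional to
\begin{equation}\label{eq:dlr}
\prod_{p:\ p\text{ has an edge in }E}e^{-\beta s(\sigma_p)}\prod_{e\in E}\lambda_G(d\sigma_e).
\end{equation}
Gibbs states are invariant under gauge transformations $\sigma_{xy}\mapsto g_x\sigma_{xy}g_y^{-1}$. A state is \emph{periodic} if it is invariant under translations by $N\Z^d$ for some $N\geq1$. A \emph{torus state} is a subsequential limit of the corresponding measures on tori of even side. Torus states exist, and they are translation invariant Gibbs states.

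\begin{defn}\label{def:gap}
For $L\ge1$, let $\alpha_\mu(L):=\sup|\Cov_\mu(f,g)|$. The supremum is over $1\le i\le d$, $t\in\Z$, and real functions $f,g$ bounded by $1$ that depend only on the edges in $\{x_i\le t\}$ and $\{x_i\ge t+L\}$, respectively. The state $\mu$ \emph{has a mass gap} if $\alpha_\mu(L)$ decays exponentially.
\end{defn}

For torus states, this is equivalent to exponential decay of all local correlations at a common rate, with arbitrary prefactors (Lemma \ref{lem:rp}). In the following statements, $C_0$ and $c_0$ are positive constants depending only on $n$ and $d$.

\begin{theorem}\label{thm:main}
Let $d\ge4$, and let $G\subseteq\Un$ be finite.
\begin{enumerate}
\item[(a)] If $\beta\ge C_0/\Delta_G$, there is exactly one periodic Gibbs state $\mu$, and
\[ \alpha_\mu(L)\le\exp(-2^{-d}\beta\Delta_GL)\quad\text{for all integers }L\ge1. \]
This part also holds for $d=3$.
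\item[(b)] If $C_0\le\beta\le c_0/\Delta_G$, no periodic Gibbs state has a mass gap. Indeed, every periodic Gibbs state $\mu$ satisfies
\begin{equation}\label{eq:slow}
\limsup_{L\to\infty}L^{\gamma}\alpha_\mu(L)=\infty\quad\text{for all }\gamma>2d.
\end{equation}
\end{enumerate}
\end{theorem}

Part (b) is a case of a theorem about compact groups.

\begin{theorem}\label{thm:general}
Let $d\ge4$ and $\beta\ge C_0$, and let $G\subseteq\Un$ be closed. Suppose that some Abelian normal subgroup of $G$ contains an element $a\ne1$ with $\beta s(a)\le c_0$. Then every periodic Gibbs state satisfies \eqref{eq:slow}.
\end{theorem}

\begin{cor}\label{cor:main}
Let $d\ge4$.
\begin{enumerate}
\item[(a)] For all but finitely many conjugacy classes of finite subgroups of $\Un$, there is a nonempty open interval of $\beta$ on which no periodic Gibbs state has a mass gap.
\item[(b)] If the Lie algebra of $G$ is not semisimple, no periodic Gibbs state has a mass gap for any $\beta\ge C_0$.
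\end{enumerate}
\end{cor}

\begin{remark}
The binary dihedral subgroup of $\mathrm{SU}(2)$ of order $4N$ has $\Delta_G=2-2\cos(\pi/N)$ for $N\geq2$. It is therefore massless for $C\le\beta\le cN^2$ and massive for $\beta\ge CN^2$. Corollary \ref{cor:main}(b) allows groups with finite center, such as $\mathrm O(2)$ and the normalizer of a maximal torus of $\mathrm{SU}(n)$.
\end{remark}

\begin{remark}
Since \eqref{eq:slow} holds in every periodic state, it is not an effect of coexistence between periodic gapped phases. The exponent $2d$ is the one predicted for plaquette correlations by the exchange of two photons. We do not prove a perimeter law, and we do not determine the order of the transitions. The constants are not optimized, and Theorem \ref{thm:main}(b) says nothing about small groups.
\end{remark}

Here is an outline of the proof of Theorem \ref{thm:general}. The conjugates of $a$ determine a torus $T$ in which $G\cap T$ is a fine mesh. By resampling each edge at most once, we turn the theory with group $G$ into the theory with group $TG$. This is exact away from a dilute set of marked edges. We enclose these edges and all large plaquettes in finite holes. Outside the holes we define a field strength $F$, and we extend it across the holes as a closed $2$-form.

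Next, we shift the edge variables by a slowly varying $1$-form. The shift must vanish in the holes. This costs little, because a slowly varying $1$-form is nearly a gradient on each hole, and gradients do not change the action. Integration by parts then shows that $F$ fluctuates at least as much as white noise on large scales. On the other hand, a closed form with summable correlations fluctuates less than white noise. An argument from ergodic theory deals with the nonlocality described in Section \ref{sec:why}.

Distances on $\Z^d$ are in the $\ell^\infty$ norm. In Sections \ref{sec:prelim}, \ref{sec:swap} and \ref{sec:resample}, constants $C,c$ depend only on $n,d$. Elsewhere they may also depend on $G,\beta,\mu$ and on fixed exponents and test functions, unless we say otherwise.

\section{Preliminaries}\label{sec:prelim}

Let $\vartheta$ be the reflection in a hyperplane $\{x_i=t\}$, $t\in\Z$. By the Markov property, the measure on an even torus is reflection positive: $\E[f\,\vartheta f]\ge0$ for real $f$ depending on one closed half of the torus. Torus states inherit this property. The following consequence is standard.

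\begin{lemma}\label{lem:rp}
Let $\mu$ be a torus state, and let $m>0$. Suppose that for all bounded local $f,g$, the covariance of $f$ with the translate of $g$ by $x$ is $O(e^{-m|x|})$. Then $\alpha_\mu(L)\le e^{-mL}$ for all integers $L\ge1$.
\end{lemma}

\begin{proof}
Let $f$ be a bounded local function of mean zero, supported in $\{x_i\le0\}$. Let $f_t$ be its translate by $-te_i$, and let $b(t):=\E[f_t\,\vartheta f_t]$, with the reflection taken in $\{x_i=0\}$. The quantity $\E[f_t\,\vartheta f_{t'}]$ depends only on $t+t'$. So Cauchy--Schwarz gives $b(t)^2\le b(t-1)b(t+1)$ for $t\ge1$. Since $b(t)=O(e^{-2mt})$, this log-convexity forces $b(t)\le e^{-2mt}b(0)\le e^{-2mt}\|f\|_2^2$. For $g$ supported in $\{x_i\ge L\}$, Cauchy--Schwarz for the reflection in $\{x_i=L\}$ gives $|\E fg|\le b(L)^{1/2}\|g\|_2$. Local functions are dense in $L^2$, and the claim follows.
\end{proof}

Packing balls in $\R^{2n^2}$ shows that, for every closed $G\subseteq\Un$ and $0<r\le R$,
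\begin{equation}\label{eq:doubling}
\lambda_G(\|g-1\|\le R)\le(3R/r)^{2n^2}\lambda_G(\|g-1\|\le r).
\end{equation}
This yields a Peierls bound that is uniform in the group. Call a unit $d$-cube \emph{$\theta$-heavy} if one of its plaquettes has $s(\sigma_p)\ge\theta$.

\begin{lemma}\label{lem:peierls}
Let $\beta,\theta>0$, and let $\mu$ be a periodic Gibbs state. There is $C_\mu<\infty$ such that any $m$ given cubes are all $\theta$-heavy with probability at most $C_\mu(Ce^{-\beta\theta/2^{d-1}})^m$.
\end{lemma}

\begin{proof}
First consider the torus of even side $N$, with partition function $Z(\beta)$. The chessboard estimate \cite{FILS,Bis} bounds the probability that $m$ given cubes are heavy by $z_N^m$, where $z_N^{N^d}$ is the probability that all cubes are heavy. Each plaquette lies in $2^{d-2}$ cubes, so
\[ z_N^{N^d}\le e^{-\beta\theta N^d/2^{d-1}}Z(\beta/2)/Z(\beta). \]
Let $b:=\lambda_G(\|g-1\|\le\beta^{-1/2})$. Fix the gauge on a spanning tree and restrict the other edges to this ball. This gives $Z(\beta)\ge e^{-CN^d}b^{(d-1)N^d+1}$. Next, \eqref{eq:doubling} gives $\int e^{-\beta s/2}d\lambda_G\le Cb$. In $Z(\beta/2)$, keep only the plaquettes that contain the direction $e_1$ and have base in $\{0\le x_1\le N-2\}$. Integrating layer by layer, we get $Z(\beta/2)\le(Cb)^{(d-1)(N-1)N^{d-1}}$. Therefore
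\[ z:=\limsup_N z_N\le Ce^{-\beta\theta/2^{d-1}}. \]

We pass to other states by a large deviation argument, as in \cite{BK}. Let $\mu$ be translation invariant, and let $q$ be the $\mu$-probability that our $m$ cubes are heavy. Place $M$ disjoint translates of this family in a box of side $N$, with $M$ of order $N^d$. Let $X$ count the translates that consist of heavy cubes. On the torus, expanding the product gives $\E(1+t)^X\le(1+tz_N^m)^M$ for $t>0$. By \eqref{eq:dlr}, the marginal of $\mu$ on the box is at most $e^{C\beta N^{d-1}}$ times that of the torus measure. Jensen's inequality now gives
\[ Mq\log(1+t)\le C\beta N^{d-1}+M\log(1+tz_N^m). \]
Letting $N\to\infty$ and then $t\to0$, we obtain $q\le z^m$. Finally, a periodic state is at most a constant times the average of its translates.
\end{proof}

We next construct the continuous group that replaces $G$. We give the skew-Hermitian matrices the inner product $u\cdot v:=\Re\Tr(u^*v)$.

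\begin{lemma}\label{lem:torus}
Let $a\ne1$ lie in an Abelian normal subgroup of $G$, with $\|a-1\|<1$. There is a nontrivial torus $T\subseteq\Un$ normalized by $G$, with Lie algebra $V$, for which the following holds. Let $\hG:=TG$. There is a symmetric random vector $u\in V$ with $\|u\|^2\le Cs(a)$, such that $e^ug\sim\lambda_{\hG}$ when $g\sim\lambda_G$ is independent of $u$.
\end{lemma}

\begin{proof}
We may assume that the normal subgroup is closed. If it is infinite, let $T$ be its identity component and let $u=0$.

Suppose that it is finite. The $G$-conjugates of $\log a$ commute. Let $V$ be their real span, and choose a basis $v_1,\dots,v_l$ among them. Then $l\le n$ and $\|v_i\|^2\le Cs(a)$. Each $e^{v_i}$ is an element of $G$ of finite order. Hence $T:=\exp V$ is compact, and it is normalized by $G$. Let $u$ be uniform on $\{\sum t_iv_i:|t_i|\le\frac12\}$. This set tiles $V$ under the lattice $\Gamma:=\sum\Z v_i$. So $e^u$ times an independent uniform element of the finite group $\exp\Gamma\subseteq G$ has law $\lambda_T$. It follows that $e^ug$ has law $\lambda_T*\lambda_G=\lambda_{\hG}$.
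\end{proof}

For $g\in\hG$, let $\Ad_g$ be the map $v\mapsto gvg^{-1}$ on $V$, and let $K:=\{\Ad_g:g\in\hG\}$. When $\|g-1\|<1$, let $\varphi(g)$ be the orthogonal projection of $\log g$ onto $V$.

\begin{lemma}\label{lem:log}
The group $K$ is finite. If $g,h\in\hG$ are within $1/10$ of the identity, then $\Ad_g=1$ and $\varphi(gh)=\varphi(g)+\varphi(h)$. Moreover, $\varphi(bgb^{-1})=\Ad_b\varphi(g)$ for all $b\in\hG$.
\end{lemma}

\begin{proof}
The group $\hG$ permutes the joint eigenspaces of $V$ in $\C^n$. An element that preserves each of them commutes with $V$, so $K$ is finite. These spaces are orthogonal, so an element that moves one of them is at distance at least $\sqrt2$ from the identity. Thus $g$ and $h$ preserve each eigenspace $W$.

For $v\in V$, the number $v\cdot\log g$ is a fixed linear combination of the traces $\Tr\log(g|_W)$. On each $W$, the difference $\Tr\log(gh)-\Tr\log g-\Tr\log h$ belongs to $2\pi i\Z$. It is continuous along the path $(g^t,h^t)$, $0\le t\le1$, so it vanishes. The last claim holds because conjugation by $b$ is an isometry that preserves $V$.
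\end{proof}

\section{Swapping across a sphere}\label{sec:swap}

In this section we prove Theorem \ref{thm:main}(a). We exchange two independent samples, as in \cite{For,AC}. In place of the knot decomposition of \cite{Cao,AC}, we use a star-shaped sphere of the kind constructed by Grimmett and Holroyd \cite{GH}.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $\Sigma,\Sigma'$ be independent samples from periodic Gibbs states $\mu,\mu'$. For $z\in\N^d$, where $\N=\{0,1,\dots\}$, let $Q_z:=\{x\in\R^d:z_i\le|x_i|\le z_i+1\text{ for all }i\}$. This is a union of $2^d$ unit cubes. Call $z$ \emph{bad} if $Q_z$ contains a plaquette with $\Sigma_p\ne1$ or $\Sigma'_p\ne1$. Apply Lemma \ref{lem:peierls} with $\theta=\Delta_G$. Any $m$ distinct points are all bad with probability at most $C_\mu C_{\mu'}\epsilon^m$, where $\epsilon:=Ce^{-\beta\Delta_G/2^{d-1}}$.

Fix $r\ge1$, and write $\mathbf1=(1,\dots,1)$. Let $\cD$ be the smallest downward closed subset of $\N^d$ that contains $r\mathbf1$, and contains $z+\mathbf1$ for every bad $z\in\cD$. Suppose that $\cD\not\subseteq[0,r+m-1]^d$. By taking a shortest derivation of a point outside this box, we find distinct bad points $z_1,\dots,z_m$ with
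\[ z_1=r\mathbf1-w_1,\qquad z_{t+1}=z_t+\mathbf1-w_{t+1},\qquad w_t\in\N^d. \]
The entries of $w_1,\dots,w_m$ sum to at most $d(r+m)$. So there are at most $2^{d(r+2m)}$ such sequences. If $C_0$ is large, then
\begin{equation}\label{eq:sphere}
\p(\cD\not\subseteq[0,r+m-1]^d)\le C_\mu C_{\mu'}2^{dr}\exp(-2^{-d}\beta\Delta_Gm).
\end{equation}

Fix a possible value $\cD_0\subseteq[0,r+m-1]^d$ of $\cD$, and let $D:=\bigcup_{z\in\cD_0}Q_z$. The event $\{\cD=\cD_0\}$ depends only on which points of $\cD_0$ are bad. On this event, $Q_z$ lies in the interior of $D$ for every bad $z\in\cD_0$. Hence all plaquettes of $\partial D$ are trivial in both samples.

Condition on both samples outside the interior of $D$, and suppose that all plaquettes of $\partial D$ are trivial in both. By Lemma \ref{lem:flat}, each boundary configuration is a gauge transform of the identity configuration. So the gauge equivalence classes of $\Sigma|_D$ and $\Sigma'|_D$ are conditionally i.i.d.

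Let $f$ be a gauge invariant function of the edges in $[-r,r]^d$. Let $g$ depend on the edges outside $(-r-m,r+m)^d$. The event $\{\cD=\cD_0\}$ is symmetric in the two classes, while $f(\Sigma)-f(\Sigma')$ is antisymmetric. Therefore
\[ \E\big[(f(\Sigma)-f(\Sigma'))g(\Sigma);\,\cD=\cD_0\big]=0. \]
Summing over $\cD_0$, we see that $|\mu(fg)-\mu'(f)\mu(g)|$ is at most $2\|f\|_\infty\|g\|_\infty$ times the right side of \eqref{eq:sphere}. The same holds if $f$ is not gauge invariant: average it over the gauge transformations in $[-r,r]^d$, which do not affect $g$.

Taking $g=1$ and $m\to\infty$ shows that $\mu=\mu'$. In particular, $\mu$ is a torus state, and Lemma \ref{lem:rp} finishes the proof.
\end{proof}

\section{A general obstruction to mixing}\label{sec:obstruction}

A $k$-form is a function on oriented $k$-cells that is odd under reversal of orientation. We write $\dd$ for the coboundary, $\langle\omega,\omega'\rangle$ for the sum of $\omega\omega'$ over positively oriented cells, and $\dd^*$ for the adjoint of $\dd$.

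Fix a smooth, compactly supported real $1$-form $A$ on $\R^d$ that is not closed. For $R\ge1$, define
\[ a_R(x,x+e_i):=R\,A_i(x/R),\qquad h_R:=\dd a_R. \]
These forms are supported within distance $CR$ of the origin. For large $R$,
\begin{equation}\label{eq:test}
|h_R|\le C,\qquad|\dd^*h_R|\le C/R,\qquad\langle h_R,h_R\rangle\ge cR^d.
\end{equation}

\begin{defn}
Let $K$ be a finite group of orthogonal maps of a Euclidean space $V$. A \emph{field strength} is a random $V$-valued $2$-form $F$ such that $\dd F=0$, each $F_p$ has all moments, and the law of $F$ is invariant under $K$ and under translations by $N\Z^d$ for some $N$. Let $\tau_j$ denote translation by $Ne_j$, acting on functions of $F$. We say that $F$ is \emph{$\gamma$-mixing} if the following hold.
\begin{enumerate}
\item[(M1)] If $f,g$ are bounded $K$-invariant functions of finitely many $F_p$, then $\Cov(f,\tau_j^tg)\to0$ as $t\to\infty$, for each $j$.
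\item[(M2)] There is $C<\infty$ such that $|\Cov(F_p\cdot F_{p'},F_q\cdot F_{q'})|\le CL^{-\gamma}$ whenever $p,p'$ have bases in a half-space $\{x_i\le t\}$ and $q,q'$ have bases in $\{x_i\ge t+L\}$, with $L\geq1$.
\end{enumerate}
\end{defn}

Both conditions concern only $K$-invariant observables. The next lemma shows that they nevertheless control $F$ itself.

\begin{lemma}\label{lem:small}
If a field strength $F$ is $\gamma$-mixing for some $\gamma>2d$, then $\E\|\langle F,h_R\rangle\|^2=o(R^d)$.
\end{lemma}

\begin{proof}
\emph{Step 1: there are finitely many eigenfunctions.} We work in the complex $L^2$ space of the law of $F$. Let $\phi_1,\dots,\phi_M$ be orthonormal eigenfunctions of $\tau_j$, and put
\[ \Phi_{ab}(F):=\frac1{|K|}\sum_{k\in K}\phi_a(kF)\overline{\phi_b(kF)}. \]
This function is $K$-invariant, and $\tau_j$ multiplies it by a constant of modulus one. By (M1), $\tau_j$ is mixing on the $\sigma$-field of $K$-invariant events. So $\Phi_{ab}$ is almost surely equal to its mean $\delta_{ab}$. Thus the $M$ vectors $(\phi_a(kF))_{k\in K}$ are almost surely nonzero and orthogonal, and $M\le|K|$.

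The span of the eigenfunctions of $\tau_j$ is therefore finite dimensional. It is invariant under every $\tau_i$, so it has a basis of joint eigenfunctions, and it does not depend on $j$. Let $\Pi$ be the orthogonal projection onto it. The mean ergodic theorem gives, for each $j$,
\begin{equation}\label{eq:proj}
\Pi=\lim_{M\to\infty}\sum_\zeta\frac1M\sum_{t=1}^M\zeta^{-t}\tau_j^t
\end{equation}
strongly, where $\zeta$ runs over the at most $|K|$ eigenvalues of $\tau_j$. This set is closed under conjugation, so the coefficient of each $\tau_j^t$ is real. Apply $\Pi$ to each coordinate of $F_p$, and set $F':=F-\Pi F$. By linearity, $\dd F'=0$.

\emph{Step 2: the correlations of $F'$ are summable.} Given $i$, choose $j\ne i$. By \eqref{eq:proj}, $F'_p$ is an $L^2$ limit of combinations $\sum_tc_tF_{p+tNe_j}$ with $\sum_t|c_t|\le1+|K|$. These combinations are bounded in $L^8$, so they converge in $L^4$. They do not move the $i$th coordinate of $p$. Hence (M2) also holds for $F'$.

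Suppose that the bases of $p$ and $q$ differ by $L\ge1$ in coordinate $i$. Put $X_t:=F'_{p+tNe_j}$ and $Y_t:=F'_{q+tNe_j}$. By stationarity and Jensen's inequality, followed by (M2),
\begin{align*}
\|\E[X_0\otimes Y_0]\|^2&\le\E\Big\|\frac1M\sum_{t=1}^MX_t\otimes Y_t\Big\|^2
=\frac1{M^2}\sum_{t,t'=1}^M\E[(X_t\cdot X_{t'})(Y_t\cdot Y_{t'})]\\
&\le CL^{-\gamma}+\frac C{M^2}\sum_{t,t'=1}^M|\E[X_t\cdot X_{t'}]|.
\end{align*}
The coordinates of $X_0$ are orthogonal to all eigenfunctions of $\tau_j$, so their spectral measures have no atoms. By Wiener's lemma, the last term tends to zero as $M\to\infty$. Thus $\|\E[F'_p\otimes F'_q]\|\le CL^{-\gamma/2}$. This is summable over $q$, since $\gamma>2d$.

\emph{Step 3: the contribution of $F'$.} Fix $v\in V$, and let $f:=v\cdot F'$. Define a symmetric matrix $S$, indexed by coordinate planes, by
\[ S_{IJ}:=N^{-d}\sum_p\sum_q\E[f_pf_q]. \]
Here $p$ runs over the plaquettes parallel to $I$ with base in $[0,N)^d$, and $q$ runs over all plaquettes parallel to $J$. Let $\Omega$ be a smooth, compactly supported $2$-form on $\R^d$. Let $\omega_R$ be lattice $2$-forms supported within distance $CR$ of the origin, with $\omega_R(p)=\Omega_I(x/R)+O(1/R)$ for $p$ parallel to $I$ with base $x$. By Step 2 and dominated convergence,
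\begin{equation}\label{eq:white}
R^{-d}\,\E\langle f,\omega_R\rangle^2\longrightarrow\int\Omega(x)^{\mathsf T}S\,\Omega(x)\,dx.
\end{equation}
In particular, $S$ is positive semidefinite.

Now let $W$ be a smooth, compactly supported $3$-form, and let $\omega_R:=\dd^*(R\,W(\cdot/R))$. Then $\Omega$ is the codifferential of $W$. Since $\dd f=0$, the left side of \eqref{eq:white} vanishes. So $S\,\Omega(0)=0$. Given distinct $i,j,l$, take $W=x_l\,dx_l\wedge dx_i\wedge dx_j$ near the origin, so that $\Omega(0)=\pm dx_i\wedge dx_j$. It follows that $S=0$. Applying \eqref{eq:white} to $h_R$ gives $\E\langle f,h_R\rangle^2=o(R^d)$.

\emph{Step 4: the contribution of $\Pi F$.} On each class $\{p+Nz:z\in\Z^d\}$, the form $\Pi F$ is a finite sum of waves $e^{i\theta\cdot z}$, with deterministic frequencies and square integrable coefficients. On this class, $h_R$ equals $g_R(x/R)$, where $x$ is the base and $g_R$ is a difference of two difference quotients of $A$. The functions $g_R$ have integral zero. Their supports, and their derivatives of each order, are bounded uniformly in $R$. By Poisson summation, $\sum_zh_R(p+Nz)e^{i\theta\cdot z}\to0$ for each fixed $\theta$. Hence $\E\|\langle\Pi F,h_R\rangle\|^2\to0$.
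\end{proof}

The main work is to build a field strength that violates the conclusion of Lemma \ref{lem:small}.

\begin{prop}\label{prop:main}
In the setting of Theorem \ref{thm:general}, let $\mu$ be a periodic Gibbs state. There is a field strength $F$ with the following properties.
\begin{enumerate}
\item[(a)] If $\alpha_\mu(L)=O(L^{-\gamma})$ with $\gamma>0$, then $F$ is $\gamma'$-mixing for all $0<\gamma'<\gamma$.
\item[(b)] $\liminf_{R\to\infty}R^{-d}\,\E\|\langle F,h_R\rangle\|^2>0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If $\alpha_\mu(L)=O(L^{-\gamma})$ for some $\gamma>2d$, then Proposition \ref{prop:main} contradicts Lemma \ref{lem:small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
We use Frobenius's commutator argument from the proof of Jordan's theorem. Choose $a\in G$ with $s(a)=\Delta_G$. We may assume that $c_0/C_0<1/8$, so that $\|a-1\|<1/2$. If $g,h$ are conjugates of $a$, then
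\[ \|ghg^{-1}h^{-1}-1\|=\|(g-1)(h-1)-(h-1)(g-1)\|\le2\|a-1\|^2<\|a-1\|. \]
By the minimality of $a$, the elements $g$ and $h$ commute. So the conjugates of $a$ generate an Abelian normal subgroup, and Theorem \ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \eqref{eq:doubling}, $\Delta_G\le C|G|^{-1/n^2}$, with $C$ depending only on $n$. So $C_0<c_0/\Delta_G$ once $|G|$ is large. There are finitely many groups of each order, and each has finitely many inequivalent representations of dimension $n$. This proves (a). In (b), the identity component of the center of the identity component of $G$ is a nontrivial normal torus. It contains elements $a\neq1$ with $s(a)$ arbitrarily small.
\end{proof}

Sections \ref{sec:resample}--\ref{sec:variance} prove Proposition \ref{prop:main}. From now on $\Sigma\sim\mu$, and $T,V,\hG,K$ are as in Section \ref{sec:prelim}.

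\section{Resampling in the continuous group}\label{sec:resample}

We first show that a single edge can hardly distinguish $G$ from $\hG$. Fix an edge $e$, and give the other edges arbitrary values in $\Un$. Let $W_e(b)$ be the product of the weights $e^{-\beta s}$ of the plaquettes containing $e$, when $e$ has the value $b$. Put $Z_e:=\int W_e\,d\lambda_G$ and $\widehat Z_e:=\int W_e\,d\lambda_{\hG}$.

\begin{lemma}\label{lem:riemann}
If $\beta s(a)\le c_0\le1$, then $e^{-\eta}\le\widehat Z_e/Z_e\le e^\eta$, where $\eta:=C\sqrt{c_0}$.
\end{lemma}

\begin{proof}
Up to an additive constant, $w(b):=\log W_e(b)$ equals $\beta\Re\Tr(bM)$, where $M$ is a sum of $2d-2$ unitary matrices. Let $\nabla$ be the gradient for left multiplication by $T$. Then $\|\nabla^2w\|\le C\beta$. Let $u,g$ be as in Lemma \ref{lem:torus}, and put $b:=e^ug$. Note that $\beta\|u\|^2\le Cc_0$.

Since $u$ is symmetric, Taylor's formula and Jensen's inequality give $\E[e^{w(b)}\mid g]\ge e^{w(g)-Cc_0}$. Hence $\widehat Z_e\ge e^{-Cc_0}Z_e$.

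In the other direction, $w(g)\ge w(b)-C\sqrt{c_0/\beta}\,\|\nabla w(b)\|-Cc_0$. Let $\nu:=W_e\lambda_{\hG}/\widehat Z_e$. Integration by parts gives $\nu(\|\nabla w\|^2)=-\nu(\Tr\nabla^2w)\le C\beta$. Jensen's inequality for $\nu$ then yields $Z_e=\E e^{w(g)}\ge e^{-C\sqrt{c_0}}\widehat Z_e$.
\end{proof}

We turn this small error into a rare defect. A percolation expansion of a small error is used in a similar way in the proof of the Mermin--Wagner theorem in \cite{ISV}.

\begin{defn}[Resampling]
Give the edge $(x,x+e_i)$ the color $(i,x\bmod2)$, and number the colors $1,\dots,D$. Distinct edges of the same color never share a plaquette. Start from $U^0:=\Sigma$, with no edge marked. An edge is \emph{frozen} if it is marked or shares a plaquette with a marked edge.

At step $t=1,\dots,D$, treat the unfrozen edges of color $t$ independently, computing $W_e$ from $U^{t-1}$. With probability $e^{-\eta}\widehat Z_e/Z_e$, replace the value of $e$ by a sample from $W_e\lambda_{\hG}/\widehat Z_e$. Otherwise keep its value and \emph{mark} it. Call the resulting configuration $U^t$, and set $U:=U^D$.
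\end{defn}

\begin{lemma}\label{lem:dlr}
Let $E$ be a finite set of edges. Condition on the marks and on $U$ outside $E$. If no edge of $E$ is frozen, the law of $(U_e)_{e\in E}$ is given by \eqref{eq:dlr}, with $\lambda_{\hG}$ in place of $\lambda_G$.
\end{lemma}

\begin{proof}
We prove by induction the same statement after step $t$, with $\lambda_{\hG}$ on the edges of color at most $t$ and $\lambda_G$ on the others. For $t=0$ it is the Gibbs property.

Condition on the marks before step $t$, and suppose that no edge of $E$ is frozen at that time. Let $E'$ be the set of unfrozen edges of color $t$ that belong to $E$ or share a plaquette with an edge of $E$. Condition also on $U^{t-1}$ outside $E\cup E'$, and on the outcomes of step $t$ outside $E'$. Those outcomes do not involve the values on $E\cup E'$. So the induction hypothesis gives the conditional law of $U^{t-1}$ on $E\cup E'$.

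The edges of $E$ all stay unfrozen exactly when no edge of $E'$ is marked. On this event, integrate out the old value of each $e\in E'$. The factor $W_e\lambda_G$ is replaced by
\[ Z_e\cdot e^{-\eta}\frac{\widehat Z_e}{Z_e}\cdot\frac{W_e\lambda_{\hG}}{\widehat Z_e}=e^{-\eta}W_e\lambda_{\hG}. \]
Thus $U^t$ has the claimed law on $E\cup E'$. Conditioning on $E'\setminus E$ completes the induction.
\end{proof}

Fix a smooth class function $\psi:\Un\to[0,1]$ that equals $1$ for $\|g-1\|\le1/200$ and $0$ for $\|g-1\|\ge1/100$. Given $U$ and the marks, declare each plaquette $p$ \emph{smooth} with probability $\psi(U_p)^4$, independently. Call the other plaquettes \emph{rough}. Let $\cB_0$ be the set of bases of marked edges and rough plaquettes.

We realize all random choices by i.i.d.\ variables attached to the edges and plaquettes. We call these variables, together with $\Sigma$, the \emph{data}. Then $(U,\cB_0)$ is a function of the data of bounded range, which commutes with translations by $2\Z^d$.

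\begin{lemma}\label{lem:dilute}
Let $\epsilon>0$. If $C_0$ is large and $c_0$ is small, in terms of $n,d,\epsilon$, then $\p(S\subseteq\cB_0)\le C_\mu\epsilon^{|S|}$ for all finite $S\subseteq\Z^d$.
\end{lemma}

\begin{proof}
Choose $\theta>0$ such that $\psi(g)=1$ whenever $s(g)\le(2d)^D\theta$. Call an edge \emph{wild} if it is resampled, and this raises the sum of $s$ over the plaquettes containing it by more than $\theta$. Within distance $1/\beta$ of the old value, $W_e$ changes by a bounded factor. So \eqref{eq:doubling} shows that $\widehat Z_e$ is at least $c\beta^{-2n^2}$ times the old value of $W_e$. Given $\Sigma$ and the earlier steps, an edge is therefore marked or wild with probability at most $2\eta+C\beta^{2n^2}e^{-\beta\theta}$, independently of the other edges of its color.

A \emph{seed} is a marked edge, a wild edge, or a cube that is $\theta$-heavy for $\Sigma$. By the above and Lemma \ref{lem:peierls}, any $m$ given edges and cubes are all seeds with probability at most $C_\mu\epsilon_0^m$. Here $\epsilon_0\to0$ as $C_0\to\infty$ and $c_0\to0$.

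Suppose that there is no seed within distance $D+2$ of $x$. By induction on $t$, we have $s(U^t_p)\le(2d)^t\theta$ for all $p$ with base within distance $D-t$ of $x$. Hence $x\notin\cB_0$. Now choose at least $c|S|$ points of $S$ whose distances from each other exceed $2D+6$. A union bound over the seeds near these points gives $\p(S\subseteq\cB_0)\le C_\mu(C\epsilon_0)^{c|S|}$.
\end{proof}

\section{Hole decomposition}\label{sec:holes}

We enclose $\cB_0$ in boxes, one scale at a time. This decomposition of a dilute set goes back to G\'acs \cite{Gac}; see also \cite{DRS}. Let $\ell_j:=100^{j+1}$.

\begin{defn}
Given $\cB_j$, an \emph{island of level $j$} is a nonempty set $I\subseteq\cB_j$ of diameter at most $\ell_j$, at distance more than $10\ell_j$ from $\cB_j\setminus I$. Let $\cB_{j+1}$ be $\cB_j$ with these islands removed. The \emph{core} and the \emph{hole} of an island are its bounding box enlarged on all sides by $3$ and by $5$, respectively. Let $H\subseteq\Z^d$ be the union of the holes of all levels. We divide $H$ into \emph{components} by joining vertices at $\ell^\infty$ distance $1$. Finally, let
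\[ J(x):=\min\{j\ge0:\text{for all }i\ge j,\text{ no point of }\cB_i\text{ is within }5\ell_i\text{ of }x\}. \]
\end{defn}

\begin{lemma}\label{lem:holes}
If the number $\epsilon$ in Lemma \ref{lem:dilute} is small in terms of $d$, then the following hold.
\begin{enumerate}
\item[(a)] $\p(J(x)>j)\le C2^{-2^j}$. In particular, $\ell_{J(x)}$ has all moments, uniformly in $x$.
\item[(b)] Almost surely, every point of $\cB_0$ lies in an island, and all components of $H$ are finite. A component whose highest hole has level $i$ has diameter at most $2\ell_i$.
\item[(c)] If $J(x)\le j$, then the bounding box of any component containing a hole of level at least $j$ is at distance more than $3\ell_j$ from $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in\cB_{j+1}$, the points of $\cB_j$ within $\ell_j/2$ of $x$ do not form an island. So there is $y\in\cB_j$ with $\ell_j/2<|x-y|\le11\ell_j$. Iterating, we attach to each point of $\cB_j$ a binary tree with $2^j$ leaves in $\cB_0$. The leaves are within $11\sum_{i<j}\ell_i\le\ell_j/9$ of the root. In particular, the trees of $x$ and $y$ above have no common leaf, so all leaves are distinct.

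The number $N_j$ of possible trees with a given root satisfies $N_0=1$ and $N_{j+1}\le(23\ell_j)^dN_j^2$. Hence $N_j\le C_1^{2^j}$, where $C_1$ depends only on $d$. With $\epsilon:=1/(4C_1)$, we get $\p(x\in\cB_j)\le C_\mu4^{-2^j}$. This gives (a), and shows that each point of $\cB_0$ is eventually removed.

A hole of level $j$ has diameter at most $1.1\ell_j$. Two such holes are more than $7\ell_j$ apart. We claim that the components of the union of the holes of level at most $j$ have diameter at most $2\ell_j$. By induction, a component formed by lower levels cannot touch two holes of level $j$. So the diameter is at most $1.1\ell_j+2(2\ell_{j-1}+1)\le2\ell_j$, as claimed. If $J(x)\le j$, all holes of level at least $j$ are more than $3\ell_j$ from $x$. They do not touch the component of $x$ formed by the lower levels. This proves (b).

For (c), let $i\ge j$ be the highest level in the component. Its bounding box has diameter at most $2\ell_i$ and contains a point of $\cB_i$. That point is more than $5\ell_i$ from $x$.
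\end{proof}

This choice of $\epsilon$ is our last requirement on $C_0$ and $c_0$.

Call a cell \emph{inner} if all its vertices lie in $H$, and \emph{outer} otherwise. An outer cell has no vertex in a core. Therefore outer edges are unfrozen, and outer plaquettes are smooth.

\section{Construction of the field strength}\label{sec:field}

We begin with parallel transport. Define a $K$-valued configuration by $k_{xy}:=\Ad_{U_{xy}}$. By Lemma \ref{lem:log}, $k_p=1$ for every smooth plaquette $p$. We remove the remaining flux level by level, in the manner of the decoder of \cite{BH}.

Put $k^0:=k$. Suppose that $k^j_p=1$ for every $p$ whose base is not in $\cB_j$. Let $Q$ be the core of an island of level $j$. All plaquettes of $\partial Q$ are trivial for $k^j$. By Lemma \ref{lem:flat}, we can change $k^j$ on the edges of $Q$ that are not in $\partial Q$ so that all plaquettes of $Q$ become trivial. This affects no plaquette outside $Q$. Do this in every core of level $j$, by a fixed translation invariant rule that uses only the values on $\partial Q$. The result $k^{j+1}$ is trivial on every plaquette whose base is not in $\cB_{j+1}$.

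Each edge is changed finitely often. The limit $\bar k$ is trivial on all plaquettes, and it agrees with $k$ on the edges of outer plaquettes. Choose $\kappa_0\in K$ uniformly, independently of the data. There is then a unique $\kappa:\Z^d\to K$ with this value at the origin such that
\begin{equation}\label{eq:frame}
\kappa_y=\kappa_x\bar k_{xy}\quad\text{for all edges }(x,y).
\end{equation}
For a positively oriented plaquette $p$ with base $x$, define
\[ F^0_p:=\begin{cases}\kappa_x\varphi(U_p)&\text{if $p$ is outer,}\\0&\text{if $p$ is inner.}\end{cases} \]

\begin{lemma}\label{lem:bianchi}
We have $\dd F^0=\sum_\cC m_\cC$, where $\cC$ runs over the components of $H$, and $m_\cC$ is the restriction of $\dd F^0$ to the $3$-cells that meet $\cC$. Each $m_\cC$ is closed.
\end{lemma}

\begin{proof}
Consider a $3$-cell whose six faces are outer. Transport the six face holonomies to one corner along suitable edges of the cell. In a suitable order and with suitable orientations, their product is $1$; this is the Bianchi identity. Each factor is within $1/100$ of the identity. Apply $\varphi$, using Lemma \ref{lem:log}. Since $\bar k=k$ on the edges of the cell, \eqref{eq:frame} shows that $\dd F^0$ vanishes on it.

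So $\dd F^0$ is supported on $3$-cells that meet $H$. All vertices of $H$ in a given cell lie in one component. This gives the decomposition. It also shows that on each $4$-cell, at most one $m_\cC$ contributes to the identity $\dd\dd F^0=0$. Hence $\dd m_\cC=0$.
\end{proof}

Let $x_\cC$ be the lexicographically least point of $\cC$. Let $\mathsf I_\cC$ be the operator of Lemma \ref{lem:poincare}, with the origin moved to $x_\cC$. Define
\begin{equation}\label{eq:F}
F:=F^0-\sum_\cC\mathsf I_\cC m_\cC.
\end{equation}
Since $3<d$, we have $\dd\mathsf I_\cC m_\cC=m_\cC$. This is the only place where we need $d\ge4$.

\begin{lemma}\label{lem:local}
The form $F$ is a field strength. Moreover, let $\Theta_x$ be the list of the variables $\bar k_{xy}$, for $y$ adjacent to $x$, and $\kappa_x^{-1}F_p$, for $p$ with base $x$. For each $r$, $\Theta_x$ agrees with a function of the data within distance $r$ of $x$, except on an event of probability at most $\delta(r)$. Here $\delta$ does not depend on $x$, and decays faster than any power.
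\end{lemma}

\begin{proof}
The term of $\cC$ in \eqref{eq:F} is bounded by $C|\cC|$. It is supported within distance $1$ of the bounding box of $\cC$. Let $p$ have base $x$, and suppose that $J(x)\le j$. By Lemma \ref{lem:holes}, the components that contribute to $F_p$ contain only holes of level less than $j$, and they lie within $\ell_j$ of $x$. So the sum is locally finite, and $\|F_p\|\le C\ell_{J(x)}^d$. Thus $\dd F=0$, and all moments are finite.

Replacing $\kappa_0$ by $k\kappa_0$, with $k\in K$, replaces $F$ by $kF$. Also, each $\kappa_x$ is uniform and independent of the data. So the law of $F$ is invariant under $K$, and under the translations in $2\Z^d$ that preserve $\mu$.

The islands, the holes and the changes to $k^i$ at level $i$ are determined from $(\cB_i,k^i)$ with range at most $20\ell_i$. The levels below $j$ therefore have total range at most $\ell_j$. If no point of $\cB_j$ lies within $5\ell_j$ of $x$, we can compute $\Theta_x$ with $k^j$ in place of $\bar k$, using only the holes of level less than $j$. Otherwise assign a default value. This defines a function of $(U,\cB_0)$ within distance $7\ell_j$ of $x$. It agrees with $\Theta_x$ when $J(x)\le j$. Now apply Lemma \ref{lem:holes}(a).
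\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(a)]
By averaging over the independent variables, we see that $\alpha_\mu(L)$ also bounds covariances of functions of the data that are bounded by $1$ and are supported in half-spaces at distance $L$. By \eqref{eq:frame}, a $K$-invariant function of finitely many $F_p$ is a function of finitely many $\Theta_x$. So (M1) follows from Lemma \ref{lem:local}.

For (M2), we need an approximation that is uniform in the distance between $p$ and $p'$. Let their bases be $x,x'\in\{x_i\le t\}$, and call $t-y_i$ the \emph{depth} of a vertex $y$. Choose $M$ larger than $|x-x'|_1$ and than both depths. Join $x$ to $x'$ by going straight to depth $M$, crossing by a shortest path at that depth, and coming straight back. This path has at most $u+2$ vertices at each depth $u$.

The variable $Z:=F_p\cdot F_{p'}$ is a function of the $\Theta_y$ along this path, because $\kappa_x^{-1}\kappa_{x'}$ is the product of $\bar k$ along it. At depth $u$, apply Lemma \ref{lem:local} with $r=L/3+u$. Then $Z$ agrees with a function of the data in $\{x_i\le t+L/3\}$, except on an event of probability at most
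\[ \delta'(L):=\sum_{u\ge0}(u+2)\,\delta(L/3+u). \]
This also decays faster than any power. The same argument applies to $Z':=F_q\cdot F_{q'}$ and the half-space $\{x_i\ge t+2L/3\}$.

Truncate $Z$ and $Z'$ at $\pm\Lambda$. Their moments are bounded uniformly, so for every $l$,
\[ |\Cov(Z,Z')|\le C\Lambda^2\big(L^{-\gamma}+\delta'(L)\big)+C_l\Lambda^{-l}. \]
Taking $\Lambda=L^{(\gamma-\gamma')/2}$ and $l$ large proves (M2).
\end{proof}

\section{Variance bound}\label{sec:variance}

It remains to prove Proposition \ref{prop:main}(b). We use the integration by parts behind the Cram\'er--Rao inequality and Mermin's inequality \cite{Mer}. The holes contain discrete variables and unknown interactions, so we first need a shift that does not touch them.

\begin{lemma}\label{lem:shift}
There is a finitely supported real $1$-form $\xi$, determined by $H$ and $R$, that vanishes on inner edges and satisfies
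\[ \E\langle\dd\xi,h_R\rangle=\langle h_R,h_R\rangle+O(R^{d-1}),\qquad\sum_p\big(\E|\dd\xi_p|^4\big)^{1/2}=O(R^d). \]
\end{lemma}

\begin{proof}
For $x$ in a component $\cC$, put $\chi(x):=R\sum_iA_i(x_\cC/R)(x-x_\cC)_i$. Put $\chi:=0$ outside $H$. Let $\omega$ equal $a_R-\dd\chi$ on inner edges and $0$ on outer edges. Define $\xi:=a_R-\dd\chi-\omega$. Then $\xi$ vanishes on inner edges, and $\dd\xi=h_R-\dd\omega$.

Both $\chi$ and $\omega$ vanish on a component unless it comes within $CR$ of the origin. So $\xi$ has finite support. On an inner edge $e$ in $\cC$, the smoothness of $A$ gives $|\omega_e|\le C\diam\cC$. If $x$ is the base of $e$, then $\diam\cC\le\ell_{J(x)}$ by Lemma \ref{lem:holes}. Hence
\[ |\omega_e|\le C\ell_{J(x)}\,1\{\ell_{J(x)}\ge|x|-CR\}. \]
By Lemma \ref{lem:holes}(a), the $L^4$ norms of the $\omega_e$ are uniformly bounded, and their sum is $O(R^d)$. Both claims now follow from \eqref{eq:test} and the identity $\langle\dd\omega,h_R\rangle=\langle\omega,\dd^*h_R\rangle$.
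\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(b)]
Fix a unit vector $v\in V$, and let $X:=v\cdot\langle F,h_R\rangle$. Condition on the marked edges, the rough plaquettes and $\kappa_0$. This determines $H$ and $\xi$. Let $E$ be the support of $\xi$. Its edges are outer, and so are the plaquettes containing them.

Condition also on $U$ outside $E$, and on the cosets $TU_e$ for $e\in E$. Since $T$ acts trivially on $V$, this determines $k$, and hence $\bar k$ and $\kappa$. The remaining variables range over a coset of the torus $T^E$. By Lemma \ref{lem:dlr} and the definition of smooth plaquettes, their density for Haar measure is the smooth function
\[ \rho\ \propto\prod_{p:\ p\text{ has an edge in }E}e^{-\beta s(U_p)}\psi(U_p)^4. \]

Let $\partial$ be the derivative along the flow
\[ U_{xy}\longmapsto\exp(t\,\xi_{xy}\,\kappa_x^{-1}v)\,U_{xy}. \]
This flow preserves Haar measure. On the edges of outer plaquettes, \eqref{eq:frame} reads $\Ad_{U_{xy}}\kappa_y^{-1}=\kappa_x^{-1}$. So the formula is consistent with reversal of edges. For the same reason, the holonomy of an outer plaquette $p$ with base $x$ moves by
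\[ U_p\longmapsto\exp(t\,\dd\xi_p\,\kappa_x^{-1}v)\,U_p. \]
Inner plaquettes do not move, and $\dd\xi$ vanishes on them. By Lemma \ref{lem:log}, $\partial F^0=(\dd\xi)v$ on the set $\{\rho>0\}$. This form is closed, so $\partial m_\cC=0$ for every $\cC$. Therefore
\[ \partial X=\langle\dd\xi,h_R\rangle\quad\text{on }\{\rho>0\}. \]

Let $Y:=-\partial\log\rho$. Under our conditioning $X$ is bounded. Both $\partial\rho$ and $\partial^2\rho$ vanish wherever $\rho$ does. So $X\rho$, extended by zero, is continuously differentiable along the flow. We use the identities $\int\partial(X\rho)=0$ and $\int\partial^2\rho=0$. Writing $\E'$ for the conditional expectation, they give
\[ \E'[XY]=\langle\dd\xi,h_R\rangle,\qquad\E'[Y^2]=-\E'[\partial^2\log\rho]. \]
Since $\log\rho$ is a sum over plaquettes,
\[ |\partial^2\log\rho|\le C\sum_{p\text{ smooth}}\big(\beta+\psi(U_p)^{-2}\big)|\dd\xi_p|^2. \]

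Now remove the conditioning. Given $U$, the plaquette $p$ is smooth with probability $\psi(U_p)^4$. Hence $\E[\psi(U_p)^{-4};\,p\text{ smooth}]\le1$. Cauchy--Schwarz and Lemma \ref{lem:shift} give $\E Y^2=O(R^d)$. Lemma \ref{lem:shift} and \eqref{eq:test} also give $\E[XY]\ge cR^d$ for large $R$. We conclude that
\[ \E X^2\ge\frac{(\E[XY])^2}{\E Y^2}\ge cR^d.\qedhere \]
\end{proof}

\appendix

\section{Topological facts}

\begin{lemma}\label{lem:flat}
Let $d\ge3$. Let $D\subseteq\R^d$ be a finite union of lattice boxes with nonempty interiors and a common center. Let $\sigma$ be a configuration on the edges of $\partial D$, with values in any group, such that $\sigma_p=1$ for all plaquettes of $\partial D$. Then $\sigma_{xy}=g_x^{-1}g_y$ for some function $g$ on the vertices of $\partial D$. Consequently, $\sigma$ has an extension to $D$ for which all plaquettes are trivial.
\end{lemma}

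\begin{proof}
The set $D$ is star-shaped about the center. Its radial function is a maximum of finitely many positive continuous functions. So $\partial D$ is a cubical complex homeomorphic to $S^{d-1}$, and its $2$-skeleton is simply connected. The product of $\sigma$ along a path in $\partial D$ therefore depends only on the endpoints. Let $g_x$ be this product from a fixed vertex to $x$. For the extension, put $g=1$ at the interior vertices.
\end{proof}

\begin{lemma}\label{lem:poincare}
There is a linear map $\mathsf I$ on finitely supported forms on $\Z^d$, lowering the degree by one, with the following properties. If $\omega$ is closed and has degree less than $d$, then $\dd\mathsf I\omega=\omega$. If $\omega$ is supported in a box containing $[0,1]^d$, then so is $\mathsf I\omega$. Finally, $\|\mathsf I\omega\|_\infty\le C\|\omega\|_1$. On $V$-valued forms we let $\mathsf I$ act on each coordinate, so that it commutes with linear maps of $V$.
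\end{lemma}

\begin{proof}
First work on $\Z$. For a finitely supported $1$-form $\omega$, let $P\omega$ place the total sum of $\omega$ on the edge $(0,1)$, and let
\[ (I\omega)(x):=\sum_{y<x}(\omega-P\omega)(y,y+1). \]
Let $P$ and $I$ vanish on $0$-forms. Then $P$ commutes with $\dd$, and $\dd I+I\dd=1-P$.

The complex of finitely supported forms on $\Z^d$ is the $d$th graded tensor power of the complex on $\Z$. With the usual signs, put
\[ \mathsf I:=\sum_{i=1}^dP^{\otimes(i-1)}\otimes I\otimes1^{\otimes(d-i)}. \]
The sum telescopes to give $\dd\mathsf I+\mathsf I\dd=1-P^{\otimes d}$, and $P^{\otimes d}$ vanishes in degrees less than $d$. Both $P$ and $I$ preserve support in an interval containing $[0,1]$. Moreover, $\|P\omega\|_1\le\|\omega\|_1$ and $\|I\omega\|_\infty\le2\|\omega\|_1$. The remaining claims follow.
\end{proof}

\end{document}
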